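\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\indx}{index}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The Morse Index Bounds the Total Curvature of a\\ Non-holomorphic Minimal Surface in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Statement and discussion of the results}

The index and the total curvature of a complete oriented minimal surface in $\R^3$ control each other. One half of this statement survives in every codimension: Ejiri and Micallef \cite{EM} proved that an immersed surface of finite total curvature in $\R^d$ satisfies
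\begin{equation}\label{EM}
\indx(\Sigma)\leqslant \frac{3}{2\pi}\int_\Sigma(-K)\,dA .
\end{equation}
As they point out, the other half fails in $\R^4$, because holomorphic curves in $\C^2$ are stable. We show that these curves are the only obstruction to a converse of \eqref{EM} in $\R^4$.

In this section, minimal surfaces are complete, connected, oriented and immersed. Such a surface is \emph{holomorphic} if it is a complex curve for some constant orthogonal complex structure, of either orientation.

\begin{thm}\label{A}
For every $I$ there is a constant $C(I)$ with the following property. If $\Sigma$ is a non-holomorphic minimal surface in $\R^4$ of finite total curvature and index at most $I$, then
\[
\int_\Sigma(-K)\,dA\leqslant C(I).
\]
In particular, such surfaces have only finitely many topological types.
\end{thm}

The same method characterises finite total curvature, with no hypothesis on the topology.

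\begin{thm}\label{Bthm}
A minimal surface in $\R^4$ has finite total curvature if, and only if, it has finite index and quadratic area growth.
\end{thm}

Write $X\colon\Sigma\to\R^4$ for the immersion and $\Sigma(E)=X^{-1}(E)$. Let $\mathcal C(I,m)$ be the class of non-holomorphic minimal surfaces of index at most $I$ for which $\Sigma(B_r(c))$ has area at most $m\pi r^2$ for every ball; here $m$ is an integer. By monotonicity these surfaces are proper. Both theorems will be deduced from the following one.

\begin{thm}\label{main}
The total curvature is finite and uniformly bounded on $\mathcal C(I,m)$.
\end{thm}

\begin{rems}\mbox{}
\begin{enumerate}[(1)]
\item In $\R^3$, finite index implies finite total curvature by the theorem of Fischer-Colbrie \cite{FC}, and lower bounds for the index are given in \cite{GNY}, \cite{R} and \cite{CM}. For hypersurfaces, the counterpart of Theorem \ref{Bthm} is due to Tysk \cite{T}, and counterparts of Theorem \ref{main} are in \cite{CKM} and \cite{BS}. The last three papers rest on the curvature estimate for stable hypersurfaces, which is false in codimension two.
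\item Earlier results of this kind in $\R^4$ concern index zero. Micallef \cite{M} proved that stable parabolic surfaces are holomorphic, and Li, Wu and Zhou \cite{LWZ} have recently removed parabolicity. Stable surfaces of quadratic area growth are algebraic \cite{EFM}.
\item Neither condition in Theorem \ref{Bthm} can be omitted, as Scherk's singly periodic surface and the graph of $e^z$ show. Quadratic area growth and \emph{finite topology} are known to imply finite total curvature \cite{Chen}. The issue in all three theorems is therefore the genus.
\item Our constants are not effective. We also do not decide whether quadratic area growth is automatic for non-holomorphic surfaces of finite index.
\end{enumerate}
\end{rems}

The article is organised as follows. In \S\ref{s2} we derive a Poincar\'e inequality from the index bound and outline the rest of the argument. In \S\ref{s3} we bound the total curvature in stable balls. Long annuli are studied in \S\ref{s4} and \S\ref{s5}, and the theorems are proved in \S\ref{s6}. Unless stated otherwise, the constants in $\lesssim$, $\approx$ and $O(\cdot)$ depend only on $I$ and $m$.

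\section{The second variation and motivation for the proof of Theorem \ref{main}}\label{s2}

Identify $\R^4$ with the complex $2\times2$ matrices satisfying $X=\mathsf e\bar X\mathsf e^T$, where $\mathsf e=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Then $X^*X=|X|^2\,\mathrm{Id}$. In a conformal co-ordinate $x+iy$,
\[
\rd X=pq^T,\qquad \db X=(\mathsf e\bar p)(\mathsf e\bar q)^T,
\]
where $p,q$ are nowhere zero holomorphic column vectors. The Gauss maps $[p],[q]$ take values in $\C P^1$, which we regard as the unit sphere. The surface is holomorphic precisely when one of them is constant. Put
\[
a=|p|^2,\quad b=|q|^2,\quad \alpha=\rd\db\log a,\quad \beta=\rd\db\log b .
\]
The area element is $ab\,dxdy$. Let $L_+$ and $L_-$ be the pull-backs of $\mathcal O(1)$ by $[p]$ and $[q]$. The $p_i$ are sections of $L_+$, the $q_j$ are sections of $L_-$, and $L_+\otimes L_-$ is the canonical bundle. We use $\sigma$ for sections of $L_-$ and $\rho$ for sections of $L_+$. With integrals taken against $dxdy$, the $L^2$ norms are
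\[
\|\sigma\|^2=\int a|\sigma|^2,\quad \|\db\sigma\|^2=\int\frac{|\db\sigma|^2}{b},\quad
\|\rho\|^2=\int b|\rho|^2,\quad \|\db\rho\|^2=\int\frac{|\db\rho|^2}{a}.
\]
Every statement below has a mirror image in which $p$ and $q$, and $+$ and $-$, are exchanged.

The complexified normal bundle is the sum of two conjugate lines, with holomorphic frames $p(\mathsf e\bar q)^T/b$ and $(\mathsf e\bar p)q^T/a$. Let $f$ and $f'$ be the coefficients of compactly supported sections of these lines. Up to a positive factor, Micallef's complexified second variation \cite{M} restricts to
\[
Q(f)=\int\big(|\db f|^2-\alpha|f|^2\big)\frac ab,\qquad
Q'(f')=\int\big(|\db f'|^2-\beta|f'|^2\big)\frac ba .
\]
Its complex bilinear form is
\[
\B(f,f')=\int \db f\,\Big(\rd f'+f'\rd\log\frac ba\Big)-\alpha ff' .
\]
Suppose that $\indx(\Sigma)\leqslant I$. The $Q$-orthogonal complement $\mathcal P$ of a maximal negative subspace has codimension at most $I$, and $Q\geqslant0$ on it. If $\mathcal P'$ is the conjugate space, then
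\begin{equation}\label{CS}
|\B(f,f')|^2\leqslant Q(f)Q'(f')\qquad(f\in\mathcal P,\ f'\in\mathcal P').
\end{equation}

Now take the columns $f=\sigma\bar p/a$ and $f'=\rho\bar q/b$, and let $Y=X-c$. The vector $\db(\bar p/a)$ is orthogonal to $\bar p$ and has squared length $\alpha/a$. Also $(\db Y)^T\bar p=0$. Hence
\begin{equation}\label{sum}
\sum_iQ(f_i)=\|\db\sigma\|^2,\qquad \sum_jQ\big((Y^Tf)_j\big)=\big\||Y|\db\sigma\big\|^2,
\end{equation}
and similarly for $f'$ and $Yf'$. These identities, and their use together with Hilbert space duality, appear in \cite{LWZ}. We add a commutator identity. Since $\sum p_if_i=\sigma$ and $\sum q_jf_j'=\rho$,
\begin{equation}\label{comm}
\sum_{i,j}\Big(\B(f_i,Y_{ij}f_j')-\B(Y_{ij}f_i,f_j')\Big)=\sum_{i,j}\int\db f_i\,p_iq_jf_j'=\int\rho\,\db\sigma .
\end{equation}
Finally, if $\sigma$ is holomorphic and $\nabla\sigma=\rd\sigma-\sigma\rd\log b$, integration by parts gives, for every test section $g'$ of the second line,
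\begin{equation}\label{EL}
\B(\sigma\bar p_i/a,g')=-\int g'\,\nabla\sigma\;\db(\bar p_i/a).
\end{equation}

Call a holomorphic section $\sigma$ \emph{null} if there are compactly supported sections $\sigma_k$, eventually equal to $\sigma$ on each compact set, with $\|\db\sigma_k\|\to0$.

\begin{lem}\label{null}
If $\Sigma$ is non-holomorphic and has index at most $I$, then every vector space of null sections of $L_-$ has dimension at most $2I$.
\end{lem}

\begin{proof}
Otherwise the space contains $\sigma\ne0$ with $\sigma_k\bar p_i/a\in\mathcal P$ for $i=1,2$ and large $k$. By \eqref{CS} and \eqref{sum}, the expression \eqref{EL} vanishes for all $g'$. As $[p]$ is not constant, $\sigma$ is parallel. Then $\beta=0$, which is a contradiction.
\end{proof}

\begin{prop}\label{poinc}
Let $\Sigma\in\mathcal C(I,m)$. The sections of $L_-$ with compact support in $\Sigma(B_r(c))$ have a subspace of codimension at most $10I$ on which $\|\sigma\|\leqslant2r\|\db\sigma\|$.
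\end{prop}

\begin{proof}
Impose $4I$ linear conditions on $\sigma$, and as many on $\rho$, so that the entries of $f,Y^Tf$ lie in $\mathcal P$ and those of $f',Yf'$ lie in $\mathcal P'$. By \eqref{CS}--\eqref{comm},
\begin{equation}\label{star}
\Big|\int\sigma\,\db\rho\Big|\leqslant\|\db\sigma\|\,\big\||Y|\db\rho\big\|+\big\||Y|\db\sigma\big\|\,\|\db\rho\| .
\end{equation}
The support of $\rho$ is an arbitrary compact set. Consider the closure of the set of all $\db\rho$ in $L^2$ with weight $1+|Y|^2$. Its annihilator consists of holomorphic sections of $L_-$ which are square integrable with weight $(1+|Y|^2)^{-1}$. A linear cut-off between $|Y|=R$ and $|Y|=2R$ shows that these are null. By Lemma \ref{null}, the $\db\rho$ allowed in \eqref{star} are therefore dense in a subspace of codimension at most $6I$. After $6I$ further conditions on $\sigma$, we may let $\db\rho\to a\bar\sigma$ in \eqref{star}. This gives $\|\sigma\|^2\leqslant2r\|\db\sigma\|\|\sigma\|$.
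\end{proof}

A connected subset of $\Sigma$ has \emph{type $+$} if its image under $[p]$ has diameter at most $1$, and \emph{type $-$} if this holds for $[q]$. We let $A$ denote the second fundamental form.

\begin{cor}\label{genus}
If $\Sigma\in\mathcal C(I,m)$ and every component of $\Sigma(B_{4r}(c))$ has a type, then $\int_{\Sigma(B_{r/2}(c))}|A|^2\,dA\lesssim1$.
\end{cor}

\begin{proof}
Take $c=0$ and $r=1$. For a properly immersed minimal surface in $B_1$, the integral of $|A|^2$ over $B_{1/2}$ is bounded in terms of the area and the genus (\cite[Theorem 3]{I}; see also \cite{W}). By monotonicity only $O(1)$ components $U$ of $\Sigma(B_4)$ meet $\Sigma(B_1)$. So it suffices to bound the genus $g$ of $U\cap\Sigma(B_1)$. We may assume that $|p_2|\leqslant|p_1|$ on $U$.

Choose a $2g$-dimensional space of closed forms $\gamma$, compactly supported in $U\cap\Sigma(B_1)$, on which the intersection pairing is nondegenerate. Let $u\in H^1_0(U)$ make $h=\gamma-du$ harmonic. The forms $h$ again make up a space of dimension $2g$. On $\{|X|>1\}$ the function $u$ is harmonic and $du=-h$. The divergence theorem, applied there to $u^2(1-|X|^{-2})X^\top$, gives $\int_{|X|>1}u^2(1-|X|^{-2})\,dA\lesssim\|h\|^2$.

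By the mean value inequality, $|u|\lesssim\|h\|$ on $S=\{2<|X|<3\}$. Thus $h\mapsto u|_S$ has bounded Hilbert--Schmidt norm. Given $\eta>0$, it follows that $\|u\|_{L^2(S)}\leqslant\eta\|h\|$ on a subspace of codimension $O(\eta^{-2})$. On this subspace Caccioppoli's inequality gives $\|h\|_{L^2(|X|>5/2)}\lesssim\eta\|h\|$. Let $\chi$ cut off between $|X|=3$ and $|X|=7/2$. Then $\sigma=\chi h^{1,0}/p_1$ satisfies $\|\db\sigma\|\lesssim\eta\|\sigma\|$. For small $\eta$, Proposition \ref{poinc} gives $2g\leqslant O(\eta^{-2})+20I$.
\end{proof}

We can now describe the proof of Theorem \ref{main}. We first show that stability forces the hypothesis of Corollary \ref{genus} on balls of a definite size. Since the index concentrates at no more than $I$ points, the total curvature is then bounded at each scale. This still allows handles to occur at very many scales of a long annulus, joining sheets which are extremely close together.

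To exclude this we study the differences of the sheets, in the spirit of the regularity theory of Almgren \cite{Al} and Chang \cite{Ch} for area minimizers. If the differences grow at a bounded rate, they are nearly homogeneous and the sheets fall into groups which no handle joins. Unbounded growth is ruled out by a maximum principle over the whole surface.

\section{Stable balls}\label{s3}

If $U$ is a compact piece of $\Sigma(B_r)$ and $\varphi$ is a smooth function on $U$, then
\begin{equation}\label{max}
\sup_U|\varphi|\leqslant\sup_{\rd U}|\varphi|+Cr\sup_U|\db\varphi| ,
\end{equation}
where $|\db\varphi|$ is measured in the induced metric. Indeed, $\Delta\varphi$ is the divergence of a field of size $|\db\varphi|$, so this is Stampacchia's estimate with the Michael--Simon Sobolev inequality.

Let $\Sigma_k$ have locally bounded area and total curvature in an open set. It is standard \cite{W} that a subsequence converges, smoothly away from a discrete set, to a proper branched minimal immersion $X$ of a possibly disconnected surface $\Gamma$. Over a point $c$ of that set, put two points of $\Gamma$ in the same class if, for all small $r$, the discs around them are limits of the same component $U_k(r)$ of $\Sigma_k(B_r(c))$. If a class is a single unbranched point, the convergence there is smooth by Allard's theorem. Every other class is called a \emph{neck}. Its \emph{multiplicity} on a part of $\Gamma$ is the sum of the local degrees of $X$ at its points in that part. Let $\Gamma^\circ$ be the complement of the necks.

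\begin{lem}\label{equal}
Let $\varphi_k$ and $\db\varphi_k$ be uniformly bounded on $U_k(r_0)$. Suppose that $\varphi_k$ converges locally uniformly on $\Gamma^\circ$ to a function which has a limit at each point of the neck. Then these limits are equal, and the oscillation of $\varphi_k$ on $U_k(r)$ tends to zero as $k\to\infty$ and then $r\to0$.
\end{lem}

\begin{proof}
Let $P$ be a polynomial whose roots are these limits. By \eqref{max}, $P(\varphi_k)$ is uniformly small on $U_k(r)$, and $U_k(r)$ is connected.
\end{proof}

If the $U_k(r_0)$ have type $+$, we speak of a $+$ neck. Lemma \ref{equal} then shows that $[p]$ has the same value at all points of the neck.

\begin{prop}\label{stable}
There is $\eta_0=\eta_0(I,m)>0$ with the following property. If $\Sigma\in\mathcal C(I,m)$ and $\Sigma(B_r(c))$ is stable, then every component of $\Sigma(B_{8\eta_0r}(c))$ has a type, and $\int_{\Sigma(B_{\eta_0r}(c))}|A|^2\,dA\lesssim1$.
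\end{prop}

\begin{proof}
By Corollary \ref{genus} we need only prove the first assertion. Let $\varrho(x)$ be the supremum of the radii $s$ for which all components of $\Sigma(B_s(x))$ have a type. This function is positive and $1$-Lipschitz. If the assertion fails, point selection and rescaling give surfaces $\Sigma_k$ which are stable in $B_{R_k}$, where $R_k\to\infty$, with $\varrho_k(0)=1$ and $\varrho_k\geqslant1/2$ on $B_{R_k}$. By Corollary \ref{genus} they subconverge to a limit $\Gamma$ as above, and each neck can be given a sign. We shall prove:
\begin{quote}
$(*)$ On each component of $\Gamma$, either $[p]$ is constant and all necks are $+$, or $[q]$ is constant and all necks are $-$.
\end{quote}
Given $(*)$, Lemma \ref{equal} shows that one Gauss map has vanishingly small oscillation on each component of $\Sigma_k(B_2)$. This contradicts $\varrho_k(0)=1$.

\emph{Step 1: the limit inequality.} Let $\D_+$ consist of the smooth sections $\sigma$ of $L_-$ over $\Gamma^\circ$ which have bounded support, vanish near the $-$ necks, and satisfy the following condition at each $+$ neck. If $|p_i|\approx|p|$ there, then the one-form $\sigma p_i$ is meromorphic near the neck, has at most simple poles, and has residue sum zero. Define $\D_-$ in the mirror way. We claim that
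\begin{equation}\label{lim}
|\B(\sigma\bar p_i/a,\rho\bar q_j/b)|\leqslant\|\db\sigma\|\,\|\db\rho\|\qquad(\sigma\in\D_+,\ \rho\in\D_-).
\end{equation}

At a $+$ neck take $r$ so small that $\rho=0$ and $\db\sigma=0$ on the discs over $B_r$. Multiply $\sigma$ by a function $\chi$ which is $0$ near the neck and $1$ near $\rd B_r$, and transplant the result to a section $\tilde\sigma_k$ on $\Sigma_k$. By duality, the $L^2$ distance on $U_k(r)$ from $\db\tilde\sigma_k$ to $\db C_c^\infty(U_k(r))$ is the supremum of $|\int\varphi_kp_i\db\tilde\sigma_k|$ over holomorphic functions $\varphi_k$ with $\|\varphi_kp_i\|\leqslant1$.

These functions are bounded on circles just inside $\rd U_k(r)$, and hence within them. By Lemma \ref{equal} any limit $\varphi$ takes a single value on the neck. The integral therefore tends to a multiple of $\sum\varphi\operatorname{res}(\sigma p_i)=0$. So we can alter $\tilde\sigma_k$ inside $U_k(r)$ to make its $\db$-energy there tend to zero. Do this at every $+$ neck, and treat $\rho$ likewise. The alterations do not affect $\B$, and \eqref{lim} follows from stability and \eqref{sum}.

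From now on, ``null'' refers to approximation by elements of $\D_\pm$ on $\Gamma^\circ$. By \eqref{lim} and \eqref{EL}, a null $\sigma$ is parallel on each component where $[p]$ is not constant. Logarithmic cut-offs at the necks and at infinity show that $q_1$ and $q_2$ are null. Hence $[p]$ or $[q]$ is constant on each component.

Consider a union of components on which $[p]$ has the same constant value, and normalise $p=(1,0)^T$. There $\rho$ is a function, and \eqref{lim} reads $|\int\db\sigma\,\rd\rho\,\bar q_j/b|\leqslant\|\db\sigma\|\|\db\rho\|$. By the Riesz theorem there is a function $\rho^\sharp$ which annihilates $\db\sigma$ for all $\sigma\in\D_+$ supported in this union, with
\begin{equation}\label{sharp}
\|\rho^\sharp-\rd\rho\,\bar q_j/b\|\leqslant\|\db\rho\| .
\end{equation}
Thus $\rho^\sharp$ is holomorphic on $\Gamma^\circ$. Testing with holomorphic forms near a $+$ neck, and then with simple poles, shows that \emph{$\rho^\sharp$ extends holomorphically over each $+$ neck and takes a single value on it.}

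\emph{Step 2: non-flat components.} Suppose that $[q]$ is not constant on a component $\Gamma_1$, and that $y\in\Gamma_1$ belongs to a $-$ neck. Either $y$ is a branch point or the neck has another point. So there is $\rho\in\D_-$ which is unbounded at $y$ and vanishes near the other necks. Choose $j$ with $|q_j|\approx|q|$ near $y$. Then $\rho^\sharp\not\equiv0$ on $\Gamma_1$ by \eqref{sharp}.

All points of this neck in $\Gamma_1$ have the same tangent line $\{z_2=0\}$, where $(z_1,z_2)$ are affine complex co-ordinates centred at $X(y)$. Near them $|\nabla\rho|\lesssim|z_1|^{-2}$ and $z_2=O(|z_1|^{1+1/m})$. Hence $z_2\rho^\sharp$ is locally square integrable. At each $-$ neck it therefore defines a holomorphic one-form, and at each $+$ neck it is bounded. As $\rho^\sharp$ is square integrable at infinity, $z_2\rho^\sharp$, extended by zero, is null. It is therefore a nonzero constant on $\Gamma_1$. But $1/|X|$ is not square integrable at infinity. This proves $(*)$ for non-flat components.

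\emph{Step 3: branched covers of a plane.} A \emph{block} is a maximal union of flat components which lie over the same oriented affine plane and are connected to each other through necks. We show that a block cannot contain both a $+$ neck and a $-$ neck of multiplicity at least two on it.

Use the linear co-ordinate $z$ of the plane, so that $p=q=(1,0)^T$, and use only sections supported on the block. Let $\F_-$ be the space of holomorphic functions which extend over each $+$ neck with a single value, and which differ from $\rd_z\rho$, for some $\rho\in\D_-$, by an $L^2$ function. Define $\F_+$ in the mirror way. By \eqref{sharp}, each of these spaces is spanned by functions which are square integrable outside a neighbourhood of one neck. We call these functions \emph{generators}.

Let $\tr$ denote the sum over the fibres of $z$, and let $\phi\in\F_+$ and $\psi\in\F_-$ be generators. At each non-exceptional neck one factor of $\phi\psi$ is bounded and the other is in $L^2$, so that neck contributes no pole to $\tr(\phi\psi)$. At the exceptional neck of $\psi$, the sum of the values of $\rho$ is holomorphic, by the residue condition, and $\phi$ takes a single value. So that neck contributes at most a simple pole. The same holds at the exceptional neck of $\phi$. A meromorphic function with at most two simple poles which is integrable at infinity vanishes. Therefore
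\begin{equation}\label{orth}
\tr(\phi\psi)=0\qquad(\phi\in\F_+,\ \psi\in\F_-).
\end{equation}

Over a point $c$ which is not the image of a neck, regard $\psi(c)$ as a vector indexed by the sheets. Suppose that $\xi\cdot\psi(c)=0$ for all $\psi\in\F_-$. Let $\eta$ be a small radial bump function at $c$, multiplied by $\xi_i$ on the $i$th sheet. For $\rho\in\D_-$, the mean value property and \eqref{sharp} give
\[
\Big|\int\eta\,\rd\rho\Big|=\Big|\int\eta\,(\rd\rho-\rho^\sharp)\Big|\leqslant\|\eta\|\,\|\db\rho\| .
\]
So $\int\eta\,\rd\rho=\int h\,\db\rho$ for some $h\in L^2$. Outside the support of $\eta$, the function $h$ is holomorphic, and it extends over each $-$ neck with a single value. Since $\db h=\rd\eta$, it continues to the fibre over $c$ with principal part a nonzero multiple of $\xi/(z-c)^2$. For a generator $\psi\in\F_-$, the function $\tr(h\psi)$ again has at most two simple poles, so it vanishes. Its residue at $c$ gives $\xi\cdot\psi'(c)=0$.

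Thus the span of the vectors $\psi(z)$ contains their derivatives, and it is locally constant where its dimension is maximal. Cut the plane along disjoint parallel rays from the images of the necks, and label the sheets. Then all $\psi(z)$ lie in a fixed space $V_-$, which they span for generic $z$. Define $V_+$ similarly. By \eqref{orth}, $V_+\cdot V_-=0$.

At a point of a $-$ neck where $z-z_0=\zeta^e$, we may take $\rho=\zeta^{-l}$ for $0<l<e$. We may also take $\rho=c_\nu/(z-z_0)$ on the various branches, where $\sum e_\nu c_\nu=0$. The leading terms of the functions $\rho^\sharp$ show that $V_-$ contains all vectors of sum zero supported on the sheets of the neck. In particular it contains $e_i-e_j$ for any two of these sheets. The same holds for $V_+$ at the $+$ necks. If both signs occurred with multiplicity at least two, connectedness would give a sheet $i$ involved in both. This is impossible, because $(e_i-e_j)\cdot(e_i-e_l)\geqslant1$.

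\emph{Step 4: necks between different planes.} Let $\Gamma_1$ be a block on which all $-$ necks have multiplicity at most one. Suppose that $y\in\Gamma_1$ lies in a $-$ neck. We first show that $\Gamma_1$ is a single plane.

The neck has another point $y'\notin\Gamma_1$. Take $\rho\in\D_-$ supported near $y$ and $y'$, with nonzero residues. Form $\rho^\sharp$ on all components which have the same constant $[p]$ as $\Gamma_1$, choosing $j$ with $q_j\ne0$ on $\Gamma_1$. Square integrable singularities at unbranched points are removable. So the only singularity of $\rho^\sharp$ on $\Gamma_1$ is a double pole at $y$, and $\rho^\sharp$ vanishes on the components of $\Gamma_1$ which do not contain $y$.

Let the component containing $y$ have degree $n$, and let $N(z)$ be the product of the values of $\rho^\sharp$ on its fibres. Then $N\not\equiv0$ has at most a double pole, and $|N|^{2/n}$ is integrable at infinity. Hence $n=1$, and $\rho^\sharp$ is a multiple of $(z-z(y))^{-2}$. This function has no zero, so no $+$ neck joins this plane to another component of the block. Thus $\Gamma_1$ is a plane.

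Suppose now that $\Gamma_1$ also meets a $+$ neck. That neck has a point on a component $\Gamma_2\ne\Gamma_1$, which has the same constant $[p]$ by Step 2. If $\Gamma_2$ is not flat, it meets no $-$ neck. If it is flat, then all $-$ necks have multiplicity at most one on its block. Indeed, otherwise Step 3 and the mirror image of what we have just proved would make that block a single plane. Moreover $y'\notin\Gamma_2$, for otherwise $\Gamma_2$ would lie over the same plane as $\Gamma_1$.

In either case $\rho^\sharp$ is holomorphic and square integrable on $\Gamma_2$, so it vanishes there. It cannot then take a single value on the $+$ neck. Together with Step 3, this shows that no block meets necks of both signs, and $(*)$ is proved.
\end{proof}

\section{Conical annuli}\label{s4}

Write points of $\R^4$ as $(z,u)\in\C\times\C$, and let $G=p_2/p_1$ vanish on the $z$-plane. We begin with a local comparison with a minimal disc.

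Let $D$ be a disc of radius $s$ in the $z$-plane, and let $D'$ be a concentric disc of radius between $s/2$ and $3s/4$. Let $U$ be a union of components of $\Sigma(D\times\{|u|<s\})$, each of which has a type, with $|u|\leqslant\eta s$ on $U$ for a small $\eta$. Assume that, within distance $\approx s$ of $\rd D$ and of $\rd D'$, the surface consists locally of positively oriented graphs $u_i$ of small slope. Put $\omega=\max_{\rd D}|u_i-u_j|$. Let $M_D$ be the small minimal graph over $D$ whose boundary values are the mean of the $u_i$. Let $\pi$ be the nearest point projection to $M_D$, and let $\nu\in\C$ be the normal co-ordinate in an orthonormal frame.

\begin{lem}\label{disc}
The surface $U$ lies within $O(\omega)$ of $M_D$. On a component of type $+$, the function $g=G-G_{M_D}\circ\pi$ satisfies, over $D'$,
\[
|g|+|\db\nu|+s|\db g|\lesssim\omega/s .
\]
The mirror statement holds with $\bar\nu$ in place of $\nu$.
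\end{lem}

\begin{proof}
Let $s=1$, and let $M_D$ be the graph of $\varphi$. Let $f$ be the squared length of the component of $(0,u-\varphi(z))$ normal to $M_D$ at $(z,\varphi(z))$. Up to cubic terms, $f$ is the squared distance to $M_D$. As $M_D$ is minimal, the trace of the Hessian of $f$ on any two-plane is at least $-C\eta f$. So $\Delta f\geqslant-C\eta f$ on $U$, and comparison with $4-|X|^2$ gives $f\lesssim\omega^2$. Elliptic estimates then give $|g|\lesssim\omega$ over $\rd D'$.

Where $g=0$, the tangent planes of $U$ and $M_D$ are complex lines for the same complex structure. The orthogonal projections onto the tangent and normal planes of $M_D$ are then complex linear. By smoothness, $|\db\pi|+|\db\nu|\lesssim|g|+|\nu|$ everywhere. Both Gauss maps are holomorphic and $|dG_{M_D}|\lesssim\eta$, so $|\db g|\lesssim\eta(|g|+\omega)$. Now apply \eqref{max}.
\end{proof}

\begin{cor}\label{noneck}
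Consider a signed neck at $z_0$ in a sequence which converges to a multiple of the $z$-plane. Suppose that the differences between the sheets and their mean, divided by numbers $\omega_k\to0$, converge away from $z_0$ to functions $v_i$ which are single-valued and harmonic near $z_0$. Then any two sheets of the neck satisfy, at $z_0$,
\[
v_i=v_j,\qquad\text{and}\qquad \db v_i=\db v_j\ \text{ or }\ \rd v_i=\rd v_j .
\]
In particular, if the $v_i$ are all constant, or all of the form $a_iz^\lambda+b_i\bar z^\lambda$ with the same real $\lambda\neq0$ and with $z_0\ne0$, then $v_i\equiv v_j$.
\end{cor}

\begin{proof}
Take a $+$ neck and use Lemma \ref{disc}. On the $i$th sheet, $\nu/\omega_k$ subconverges to $v_i+h$. Here $h$ is bounded, harmonic and independent of $i$, so it is smooth at $z_0$. Also $g/\omega_k$ converges to a fixed nonzero multiple of the conjugate of $\db(v_i+h)$. Apply Lemma \ref{equal} to both functions.
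\end{proof}

Let $\Theta(r)$ be the area of $\Sigma(B_r)$ divided by $\pi r^2$, and fix a small $\delta_0=\delta_0(I,m)$. The annulus $\{r_1<|x|<r_2\}$, where $r_2\leqslant\infty$, is \emph{conical} if $\Theta(r_2)-\Theta(r_1)\leqslant\delta_0$ and $\Sigma(B_{|x|/20}(x))$ is stable for every $x$ in it. The same definition applies with any centre.

We use the variable $t=(\log|x|)/m!$, and write $d(t)$ for the distance from $t$ to the ends of its interval. A \emph{window} is a unit interval of $t$. Our statements about annuli are always understood to hold after $O(1)$ windows have been discarded at each end.

By Proposition \ref{stable}, the total curvature in each window is bounded. The small total curvature estimate \cite{W} and point selection then give a set $Z$ of \emph{marked points}, with $O(1)$ in each window, such that
\[
|A|\lesssim |X|^{-1}+\operatorname{dist}(X,Z)^{-1}.
\]
A point $x$ is \emph{clean} if its distance from $Z$ is at least a fixed small multiple of $|x|$. Each window contains a clean shell of definite width. If $\delta_0$ is small, monotonicity and compactness show that $\Sigma$ is smoothly close to planes through the origin at clean points.

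\begin{lem}\label{planes}
There is $\gamma>0$ such that the following holds, with $\ep(t)=e^{-\gamma d(t)}$. There is a set $\Pi$ of at most $m$ oriented planes through the origin such that, at clean points, each sheet is $O(\ep)$-close to a member of $\Pi$ in the scale-invariant $C^2$ norm.

After deleting $O(1)$ windows, the surface over each remaining interval is a disjoint union of pieces, each lying within $O(\ep|x|)$ of one plane. The planes attached to sheets of different pieces are at distance at least a large multiple of $\ep$.
\end{lem}

\begin{proof}
Rescale a clean shell to unit size, and let $e^2$ be the integral of $|X^\perp|^2$ over it. The field $X^\perp$ is a Jacobi field and $A(X^\top,\cdot)=-\nabla^\perp X^\perp$. As $A$ is trace-free, $|A|+|X^\perp|\lesssim e$ in the middle of the shell.

Each curve $c$ of the spherical slice, parameterised by arc length, therefore satisfies $c''+c=O(e)$ and $(c''+c)\cdot c=0$. If $c_k$ are its Fourier coefficients and $\omega_k$ their frequencies, then $\sum(1-\omega_k^2)|c_k|^2=0$. The terms with $|\omega_k|$ not close to $1$ contribute $O(e^2)$. So the length of $c$ is within $O(e^2)$ of $2\pi\Z$. The enclosed area is $\frac12\oint|X^\top|$, so $|\Theta-n|\lesssim e^2$ for an integer $n$ which is the same in all windows.

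By monotonicity, $e^2$ is at most a constant times the increment of $\Theta$ across the window. Iteration from the two ends gives $|\Theta-n|\lesssim\ep^2$, and hence $e\lesssim\ep$. Thus $|X||A|+|X^\perp|/|X|\lesssim\ep$ at all clean points. Along a clean path the tangent plane moves by $O(\ep)$ in each window. We take for $\Pi$ the planes of the sheets in the middle of the annulus, or their limits if $r_2=\infty$. Near marked points the height is controlled by the convex hull property.

Fix a large $L$, and delete the windows in which some distance between members of $\Pi$ lies in $[\ep,L\ep]$. On each remaining interval $\Pi$ falls into classes of diameter at most $\ep$, separated by $L\ep$. Suppose that, for $L\to\infty$, different classes were joined near marked points. In the limit they would be joined by a neck. Let $\theta$ be the diameter of the set of planes involved in it. If $\theta\not\to0$, we obtain distinct oriented planes with a common nonzero vector and a common value of $[p]$ or $[q]$, which is impossible. If $\theta\to0$, we contradict Corollary \ref{noneck} with $\omega_k=\theta$ and $\lambda=1$.
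\end{proof}

Take one of these pieces, with the $z$-plane as its plane, and pull it back under
\[
z=e^{m!\tau},\qquad \tau=t+i\theta\in\R\times\R/2\pi\Z .
\]
Over a clean shell the sheets are now single-valued graphs. A \emph{stack} is a union of components of this pull-back over an interval of $t$. For integer $t$, let its \emph{width} $W(t)$ be the largest distance between two of its points over the same $\tau$, for $|\operatorname{Re}\tau-t|\leqslant1$. Its \emph{relative width} is $w(t)=e^{-m!t}W(t)\lesssim\ep$.

By Lemma \ref{disc}, the width is controlled by the differences of the sheets at nearby clean points. There the sheets are uniformly real analytic, so the three-circles inequality gives $\vartheta>0$ with
\begin{equation}\label{crude}
w(t)\lesssim w(t')^\vartheta\qquad(|t-t'|\leqslant20).
\end{equation}

\section{The separation between the sheets}\label{s5}

Fix a stack with at least two sheets, no two of which coincide. Cover its cylinder by discs of a fixed small size, and glue the graphs $M_D$ of Lemma \ref{disc} by a partition of unity. On overlaps they differ by $O(w)$ in every scale-invariant $C^k$ norm. We obtain a smooth graph $M$, which is $O(\ep)$-close to the plane, has scale-invariant mean curvature $O(w)$, and lies within $O(w)$ of the stack. Here $w$ is taken over neighbouring windows.

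Solving a Beltrami equation with coefficient $O(\ep^2)$, we change $\tau$ slightly so that it is conformal on $M$. Away from marked points the sheets are normal graphs over $M$, given by complex functions in an orthonormal frame. Let $v=(v_i)$ denote these functions \emph{minus their mean}. Norms and inner products include the sum over the sheets.

The next lemma allows us to integrate by parts as if there were no handles. A \emph{segment} is the region between clean circles in consecutive windows.

\begin{lem}\label{holes}
There are $N_0$ and $C_1$ with the following property. Let $N\geqslant N_0$, and let $w\leqslant N^{-C_1}$ near a segment. Then one can remove $O(1)$ discs of radius at most $N^{-50}$ from the segment, called \emph{holes}, outside which the sheets are graphs and
\begin{equation}\label{eq}
|\Delta v|\lesssim\ep(|v|+|\nabla v|)+N^{-10}\omega .
\end{equation}
On the boundary of each hole,
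\begin{equation}\label{bdry}
\oint\Big(\Big|\sum_i\rd v_i\,\rd\bar v_i\Big|+\omega|\nabla v|+\omega^2\Big)\lesssim N^{-10}\omega^2 .
\end{equation}
Here $\omega$ is the largest distance between sheets within $O(1/N)$ of the point in question, and $\omega\lesssim N\|v\|_{L^2}$, with the norm taken outside the holes on a neighbourhood of size $O(1/N)$. The sum in \eqref{bdry} may be restricted to any substack.
\end{lem}

\begin{proof}
By the pigeonhole principle there is $\delta=N^{-50m10^l}$, with $l\lesssim1$, such that no two marked points of the segment are at a distance in $[\delta^3/2,3\delta^{1/3}]$. The marked points then form clusters. The holes are the discs of radius $\delta$ about one point of each cluster.

Take $C_1$ so large that $w$ is smaller than a high power of $\delta$. At distance at least $\delta^3/4$ from the marked points, the sheets are graphs whose first few derivatives are $O(w^{1/2})$. Their differences solve a linear elliptic system whose coefficients are within $O(w^{1/2})$ of those of the Jacobi operator of $M$. In the conformal co-ordinate that operator is $\Delta+O(\ep)\nabla+O(\ep)$. Interior estimates give \eqref{eq}. They also give $|v|\lesssim N\|v\|_{L^2}$ at distance $\gtrsim1/N$ from the marked points, and Lemma \ref{disc} extends this bound to $\omega$.

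Centre $\tau$ at a hole, and apply Lemma \ref{disc} on a disc of radius $\approx1/N$. Let $y_i$ be the difference between the $i$th sheet and $M_D$, both written as graphs over $M$. Then $|y_i|\lesssim\omega$. To first order, $G$ measures the antilinear part of the slope. So the estimate for $g$ gives
\[
|\db y_i|\lesssim N\omega\qquad\text{on }\delta^3<|\tau|<\delta^{1/3}
\]
for a sheet belonging to a component of type $+$. For type $-$ the same holds with $\rd y_i$.

Each $y_i$ is single-valued on a cover of this annulus of degree at most $m$. Subtract a Cauchy transform on that cover, and expand the remainder in a Laurent series. This shows that the oscillation of $y_i$ on $|\tau|\approx\delta$ is $O((N\delta^{1/3}+\delta^{2/(3m)})\omega)$. Hence $|\nabla y_i|\lesssim\delta^{1/(4m)-1}\omega$ on $|\tau|=\delta$.

The sum of the $y_i$ over one component is single-valued. For it the same argument gives oscillation $O((N\delta|\log\delta|+\delta^{2/3})\omega)$, and hence gradient $O(\delta^{-1/3}\omega)$. Since $v_i$ is $y_i$ minus the mean of all the $y_j$, summing over any union of components gives
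\[
\Big|\sum\rd v_i\,\rd\bar v_i\Big|\lesssim\sum|\rd y_i||\db y_i|+\delta^{-2/3}\omega^2\lesssim\big(N\delta^{1/(4m)-1}+\delta^{-2/3}\big)\omega^2 .
\]
As $\delta^{1/(4m)}\leqslant N^{-12}$, this proves \eqref{bdry}.
\end{proof}

All integrals in this section are taken outside the holes. Note that $4\sum\rd v_i\rd\bar v_i=|v_t|^2-|v_\theta|^2-2i\,v_t\cdot v_\theta$. Thus \eqref{bdry} controls the boundary terms which arise when \eqref{eq} is multiplied by $v$ or by $v_t$.

\begin{lem}\label{three}
Let $\lambda\in\frac12+\Z$ with $|\lambda|\leqslant N$, and let $E_j$ be the integral of $|e^{-\lambda t}v|^2$ over $|t-j|\leqslant\frac12$. If $w\leqslant N^{-C_1}$ near $[j_1,j_2]$, then
\begin{equation}\label{3ann}
\sum_{j_1<j<j_2}E_j\leqslant C_2(E_{j_1}+E_{j_2}),
\end{equation}
where $C_2$ is independent of $\lambda$ and $N$. The same holds for $\lambda$ in a compact subset of $\R\setminus\Z$, with all constants depending on that subset.
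\end{lem}

\begin{proof}
Put $\mathcal E^2=\sum_{j_1\leqslant j\leqslant j_2}E_j$. Let $\chi(t)$ cut off inside the two end windows, and set
\[
y=\chi e^{-\lambda t}v,\qquad f=y_{tt}+2\lambda y_t+\lambda^2y+y_{\theta\theta}.
\]
Multiply $f$ by $y_t$ and by $y$, and integrate. By \eqref{bdry} the holes contribute $O(N^{-6}\mathcal E^2)$, so
\[
\|y_t\|\lesssim\frac{\|f\|}{|\lambda|}+N^{-3}\mathcal E,\qquad
\|\nabla y\|\lesssim|\lambda|\,\|y\|+\frac{\|f\|}{|\lambda|}+N^{-3}\mathcal E .
\]
On a clean shell, expand each sheet in a Fourier series in $\theta$. Test the equation for the $k$th coefficient against a bump function of $t$. As $|\lambda^2-k^2|\gtrsim|\lambda|$, we obtain, on the shell,
\begin{equation}\label{gap}
\|y\|\lesssim\|y_t\|+\|f\|/|\lambda| .
\end{equation}
Integration along the lines $\theta=\text{const}$ extends \eqref{gap} to each segment. The lines which meet a hole fill a set of measure $O(N^{-50})$ in each segment, and contribute $O(N^{-3}\mathcal E)$ in all. Finally, \eqref{eq} and Caccioppoli's inequality in the end windows give
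\[
\|f\|\lesssim(\sup\ep)\big(|\lambda|\,\|y\|+\|\nabla y\|\big)+N^{-9}\mathcal E+|\lambda|(E_{j_1}+E_{j_2})^{1/2}.
\]
For small $\sup\ep$ and large $N_0$, these estimates combine to give \eqref{3ann}.
\end{proof}

The first consequence is that very fast growth persists.

\begin{lem}\label{steep}
For every $R$ there is $L$ with the following property. If $W(t_0+l)\geqslant LW(t_0)$ for some $1\leqslant l\leqslant5$, then for all $t\geqslant t_0+20$,
\[
w(t)\leqslant1/R,\qquad w(t)\geqslant R\,w(t-10),\qquad w(t)\geqslant R\,w(t_0+5).
\]
The same holds with the direction of $t$ reversed.
\end{lem}

\begin{proof}
Take a large half-integer $\lambda=N$. If $L$ is large, then $w(t_0)\lesssim1/L$, and \eqref{crude} gives $w\leqslant N^{-C_1}$ within $20$ windows of $t_0$. Also $\sum_{t_0<j<t_0+9}E_j\geqslant2C_2E_{t_0}$.

As long as $w\leqslant N^{-C_1}$ up to $t+3$, where $t\geqslant t_0+9$, inequality \eqref{3ann} gives $\sum_{t_0<j<t}E_j\leqslant2C_2E_t$. Therefore
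\begin{equation}\label{grow}
W(s)\lesssim Ne^{-N(t-s-3)}W(t)\qquad(t_0+3\leqslant s\leqslant t-3).
\end{equation}
Suppose that the bound $w\leqslant N^{-C_1}$ first failed at $t+4$. Then \eqref{grow} would give $w(t-10)\lesssim Ne^{-7N}$, whereas \eqref{crude} would give $w(t-10)\gtrsim N^{-C_1/\vartheta}$. For large $N$ this is impossible. So the bound on $w$ and \eqref{grow} hold throughout.
\end{proof}

The second consequence concerns the opposite case. The exponential decay in its proof comes from a \L ojasiewicz-type inequality, as in \cite{S}.

\begin{lem}\label{split}
Suppose that $W(t\pm1)\leqslant LW(t)$ throughout, and allow constants to depend on $L$. After deleting $O(1)$ windows, the stack over each remaining interval is the disjoint union of two nonempty stacks. If sheets $i$ and $j$ lie in different ones, then $\sup|v_i-v_j|\gtrsim W(t)$ on every clean circle.
\end{lem}

\begin{proof}
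Our bounds will not depend on the length of the interval, so by exhaustion we may assume that it is finite.

\emph{Step 1: the rate of growth.} Apply \eqref{3ann} with one end at the index where $E_j$ is least, and iterate. This shows that, up to constants, $e^{-\lambda t}W$ decreases exponentially until that index and increases exponentially afterwards. The rate is uniform for $\lambda$ in a compact subset of $\R\setminus\Z$.

Fix a small $\lambda_0>0$. Cut the interval at these indices for a fine finite grid of values $\lambda$ with $\operatorname{dist}(\lambda,\Z)\geqslant\lambda_0$ and $|\lambda|\leqslant\log L+2$. On a long subinterval, the change from growth to decay can occur only across an integer. So we may assume that, for some $\lambda\in\Z$, the function $\tilde W=e^{-\lambda t}W$ satisfies
\[
\tilde W(t)\lesssim e^{\lambda_0|t-t'|}\tilde W(t').
\]
We now measure $d(t)$ from the ends of this subinterval, which only increases $\ep$. We take $\lambda_0$ small compared with the exponential rates below, none of which depends on it. In each segment, apply Lemma \ref{holes} with $N\approx\ep^{-1/C_1}$. Then $\|\nabla v\|\lesssim W$ on each window, and our integrations by parts have errors $O(\ep^\kappa W^2)$ per window, for a small $\kappa>0$.

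We shall attach to each window an unordered tuple $x(t)$ of mean zero, with one entry for each sheet, and prove the following two statements.
\begin{enumerate}[(a)]
\item For any fixed $\eta>0$, we have $\|v_t-\lambda v\|\leqslant\eta W$ outside $O_\eta(1)$ windows; if $\lambda=0$, we have $\|\nabla v\|\leqslant\eta W$ there.
\item Outside these windows, $x/|x|$ has bounded total variation.
\end{enumerate}

\emph{Step 2: the case $\lambda\ne0$.} Put $y=e^{-\lambda t}v$, and let $q_j$ be the integral of $|y_t|^2$ over the $j$th window. For clean circles, multiplication by $y_t$ gives
\[
\Big[\oint|y_\theta|^2-\lambda^2|y|^2-|y_t|^2\Big]_{t_1}^{t_2}=4\lambda\int_{t_1}^{t_2}\!\oint|y_t|^2+O\Big(\sum\ep^\kappa\tilde W^2\Big).
\]
In the middle of a clean shell, Fourier expansion shows that each sheet of $y$ is within $O((q_j+\ep^\kappa\tilde W^2)^{1/2})$, in $C^1$, of a function $a_ie^{i\lambda\theta}+b_ie^{-i\lambda\theta}$. These functions lie in the kernel of the quadratic form in brackets. Therefore
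\[
\sum_{j_1<j<j_2}q_j\lesssim q_{j_1}+q_{j_2}+\sum_{j_1\leqslant j\leqslant j_2}\ep^\kappa\tilde W^2 .
\]
Iteration over intervals centred at $j$ gives $q_j\lesssim e^{-2c\,d(j)}\tilde W(j)^2$ for some $c>0$. This proves (a). Let $x$ be the tuple of pairs $(a_i,b_i)$. Matching the sheets of consecutive shells along a clean strip gives $|x(t+1)-x(t)|\lesssim e^{-c\,d(t)}|x(t)|$, which proves (b).

\emph{Step 3: the case $\lambda=0$; a gradient bound.} Here the sheets may drift linearly in $t$, so the argument is different. Take norms on the cylinder with a fixed bump function centred at $t$, positive on $[t-3,t+3]$, as weight. Put $H=\|v\|^2\approx W^2$, $T_1=\|v_t\|^2$ and $T_2=\|v_\theta\|^2$. Up to errors $O(\ep^\kappa W^2)$,
\begin{equation}\label{ode}
H'=2\langle v,v_t\rangle,\qquad H''=2(T_1+T_2),\qquad (T_1-T_2)'=0 .
\end{equation}
These identities also hold on a substack, and with a constant of size $O(W)$ subtracted from $v$. Let $c$ be the value of $T_1-T_2$ at the midpoint. Then $T_1-T_2=c+O(\ep^\kappa W^2)$. We claim that
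\begin{equation}\label{grad}
T_1+T_2\lesssim|c|+\ep^{\kappa/10}W^2 .
\end{equation}

If not, take a sequence of stacks and points $t_k$ at which the ratio of the two sides is greatest and tends to infinity. Then $d(t_k)\to\infty$. Translate $t_k$ to $0$ and normalise $T_1(0)+T_2(0)=1$. Now $c$ and the errors tend to zero, and $T_1+T_2$ grows at most at a small exponential rate.

Group together the sheets which remain at bounded distance from each other. By Corollary \ref{noneck}, applied to constants, no neck joins different groups. Subtract a constant from each group and pass to the limit. For each group, \eqref{ode} then holds exactly on $\R$, and $H\lesssim e^{|t|/2}$. The constants $T_1-T_2$ of the groups have sum zero.

Consider a group with $T_1-T_2\leqslant0$ and $H\not\equiv0$. Its frequency $n=H'/2H$ satisfies
\[
n'\geqslant2\|v_t-nv\|^2/H .
\]
So $n$ is monotone, $|n|\leqslant1/4$, and the right-hand side is integrable. A nonzero limit of $n$ at $\pm\infty$ would contradict \eqref{gap} with $\lambda$ equal to that limit. Hence $n=0$, the function $H$ is constant, and $T_1=T_2=0$. Thus no group has $T_1-T_2<0$. All groups then have $T_1-T_2=0$, and so $T_1=T_2=0$ for all of them. This contradicts the normalisation and proves \eqref{grad}.

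\emph{Step 4: the case $\lambda=0$; bounded variation.} Let $x(t)$ consist of the averages of the sheets over a clean shell. Let $J$ be the convex hull of the set where $\ep^{\kappa/10}W^2\leqslant|c|$. Outside $J$ we have $\|\nabla v\|\lesssim\ep^{\kappa/20}W$, which gives (a) and (b) there.

On $J$, normalise $|c|=1$. Then $W^2\lesssim\ep^{-\kappa/10}$, so the errors in \eqref{ode} are small and are $O(W^{-18})$. Hence $T_1+T_2\approx1$ and $H''\approx1$. Let $t_0$ minimise $H$ on $J$, and put $s=|t-t_0|$ and $s_0=H(t_0)^{1/2}\gtrsim1$. Then $W\approx s_0+s$. This gives (a) on $J$, and (b) on the part where $s\leqslant s_0$.

By symmetry it remains to treat the part $s_0\leqslant s\leqslant s_1$ of $J$ with $t>t_0$. Put
\[
\Phi=cs^2-sH'+H,\qquad \Psi=\|sv_t-v\|^2=\Phi+s^2T_2+O(s^{-16}).
\]
Then $|\Phi|\lesssim s^2$, and \eqref{ode} gives
\[
\Phi'=-4sT_2+O(s^{-17}),\qquad (s^{-4}\Phi)'=-4s^{-5}\Psi+O(s^{-21}).
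\]
Integrating the first equation from $s_0$ and the second from $s_1$, we find that $|\Phi|\lesssim s_0^2+s^4/s_1^2$. The same equations now give
\[
\int_s^{2s}(\Psi+s^2T_2)\lesssim s\,(s_0+s^2/s_1)^2 .
\]
From one window to the next, $x/s$ changes by $O((\Psi^{1/2}+sT_2^{1/2}+1)/s^2)$. By the Cauchy--Schwarz inequality, its variation on $[s,2s]\cap[s_0,s_1]$ is $O(s_0/s+s/s_1)$. The sum over dyadic intervals is bounded, and $|x|\approx s$. This proves (b).

\emph{Step 5: the splitting.} A tuple of mean zero and norm one can be divided into two parts at distance at least $c(m)>0$. By (b), after $O(1)$ cuts such a division of $x/|x|$ persists on each interval. If $\eta$ in (a) is small, continuation along clean paths respects the division.

Nor can the two parts be joined near a marked point. Otherwise, letting $\eta\to0$ and dividing by $W$, we would obtain a neck joining two distinct functions $a_ie^{\lambda\tau}+b_ie^{\lambda\bar\tau}$. This is excluded by Corollary \ref{noneck}. The two parts are the required stacks.
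\end{proof}

\section{Proof of Theorems \ref{A}, \ref{Bthm} and \ref{main}}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\Sigma_k\in\mathcal C(I,m)$ and $\int_{\Sigma_k}(-K)\,dA\to\infty$, where infinite values are allowed. We pass to subsequences freely, and constants may now depend on the sequence but not on $k$.

Identifying points at which the immersion has the same oriented germ gives a quotient in $\mathcal C(I,m)$, of which $\Sigma_k$ is a covering of degree at most $m$. So we may assume that distinct sheets with the same orientation never coincide.

\emph{Step 1: decomposition of $\R^4$} (compare \cite{CKM}, \cite{BS}). Let $r(x)$ be the supremum of the radii of the balls about $x$ in which $\Sigma_k$ is stable. This function is positive and $1$-Lipschitz, and it tends to infinity with $|x|$. It is finite by Micallef's theorem.

Choose points $c_1,c_2,\dotsc$ in turn, with $c_j$ minimising $r$ among the points $x$ for which $|x-c_i|\geqslant4r(x)$ for all $i<j$. The balls of radius $\frac32r(c_j)$ about the $c_j$ are disjoint and unstable, so the process stops after at most $I$ steps. For any $x$, the first $j$ with $|x-c_j|<4r(x)$ also has $r(c_j)\leqslant r(x)$. Therefore
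\begin{equation}\label{rad}
r(x)\geqslant\tfrac15\min_j\big(|x-c_j|+r(c_j)\big).
\end{equation}

Call a sequence of annuli \emph{long} if $r_2/r_1\to\infty$. Call a sequence of regions \emph{thick} if, after translation and rescaling, it converges to a ball with finitely many disjoint balls removed, on a neighbourhood of which $r$ is bounded below. By Proposition \ref{stable}, the total curvature over a thick region is bounded.

We may assume that all ratios of the numbers $r(c_j)$ and $|c_i-c_j|$ converge in $[0,\infty]$. Grouping the $c_j$ by scale and using \eqref{rad}, we divide $\R^4$ into finitely many thick regions and long annuli, one of which is unbounded. As $\Theta$ is monotone and bounded, finitely many further cuts make the annuli conical. Whenever we cut an annulus, the deleted windows and the intervals of bounded length are added to the thick regions.

We now prove the following statement by downward induction on $n$.
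\begin{quote}
$(P_n)$ There is such a decomposition in which, over every annulus, Lemma \ref{planes} and repeated use of Lemma \ref{split} have divided the surface into stacks of at most $n$ sheets.
\end{quote}
Lemma \ref{planes} gives $(P_m)$. Assume $(P_n)$ for some $n\geqslant2$. It suffices to show that each of its stacks with exactly $n$ sheets satisfies the hypothesis of Lemma \ref{split}, with $L$ independent of $k$.

\emph{Step 2: tuples of sheets.} Enlarge each thick region so that it overlaps the adjacent annuli in a large fixed number of windows. Its total curvature is bounded, and each bubble carries a definite amount of curvature. By the usual bubbling argument, we can remove finitely many long annuli, inside small balls about the concentration points, so that two conditions hold. The scale-invariant curvature is small on the new annuli, and the rescaled curvature is bounded on all the remaining regions.

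After subdivision, the new annuli are conical and have no marked points. We cut them by Lemma \ref{planes}. Every set of sheets in one of the resulting pieces is then a stack. We enlarge the regions to overlap these annuli as well.

We now have finitely many regions $\Omega'$, near each of which the rescaled $\Sigma_k$ converge smoothly to an immersed surface $\Gamma$. Place the boundary spheres of $\Omega'$ in clean shells of the annuli. Let $\Omega\Subset\Omega'$ be obtained by moving these spheres slightly within the same shells.

Consider the $n$-tuples of distinct points of $\Gamma$ over $\Omega'$ at which the oriented germs agree. By analyticity, they form a finite covering of some components of $\Gamma$. Altogether these coverings have finitely many components $Y$. Along each $Y$, the corresponding sheets of $\Sigma_k$ are $n$ normal graphs. Let $\omega_k$ be the diameter of their values, and put $h_k(Y)=\sup_Y\omega_k>0$. Call $Y$ \emph{wild} if
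\[
\sup_{Y\cap\Omega}\omega_k=o\big(h_k(Y)\big).
\]
If $Y$ is not wild, the differences of the graphs, divided by $h_k(Y)$, converge to Jacobi fields which are not all zero. By unique continuation, the supremum of $\omega_k$ over any fixed open subset of $Y$ is then comparable to $h_k(Y)$.

Suppose that a stack of $n$ sheets over one of the annuli has $W(t_k+l)/W(t_k)\to\infty$, where $1\leqslant|l|\leqslant5$. By Lemma \ref{steep}, its relative width keeps growing in that direction, at a rate which tends to infinity, while still tending to zero with $k$. This cannot continue for ever, so the direction leads to a finite end of the annulus. In the overlap at that end, the $n$ sheets converge to the same germ, and their separations on different clean circles are not comparable. So \emph{they determine a wild component}. It remains to prove that there are none.

\emph{Step 3: there is no wild component.} If there were, choose a wild $Y$ for which $h_k(Y)$ is greatest. Take a tuple in $Y$ at which $\omega_k\geqslant h_k(Y)/2$. It lies over $\Omega'\setminus\Omega$, and hence in a clean shell of one of the annuli.

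Suppose first that its sheets were divided by Lemma \ref{planes}, or by one of the applications of Lemma \ref{split}, and consider the first such division. In the first case, let $\mu$ be the diameter of the set of their planes. In the second, let $\mu$ be the relative width of the stack which was divided. The tuple has diameter $O(\mu)$. Continue it along a clean path to a clean circle a few windows inside $\Omega$. The separation statements of the two lemmas show that its diameter is $\gtrsim\mu$ somewhere on that circle. This contradicts wildness.

So the $n$ sheets lie in one of our stacks. By $(P_n)$, or because the annulus is one of the new ones, they form a stack themselves. Its relative width at this shell is $\gtrsim h_k(Y)$. Five windows inside $\Omega$, its relative width is $O(\sup_{Y\cap\Omega}\omega_k)$, because the width is controlled at clean points. Thus Lemma \ref{steep} applies in the direction leading out of $\Omega$. At the other end of the annulus it produces a wild component $Y'$ with $h_k(Y')/h_k(Y)\to\infty$. This contradicts the choice of $Y$.

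We have proved $(P_{n-1})$, and hence $(P_1)$. By Allard's theorem, a stack with one sheet is a smooth graph with $|X||A|\lesssim\ep$. Its total curvature is therefore $O(\int\ep^2dt)=O(1)$. There are finitely many stacks and thick regions, so the total curvature of $\Sigma_k$ is bounded. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By the theorem of Chern and Osserman \cite{CO}, $\Sigma$ is a closed Riemann surface $\bar\Sigma$ of genus $g$ with finitely many punctures, over which the Gauss maps extend. If the ends have multiplicities $m_j$, then $\rd X$ has poles of orders $m_j+1$. Hence
\[
\deg L_++\deg L_-=2g-2+\sum(m_j+1).
\]
Holomorphic sections of $L_\pm$ over $\bar\Sigma$ are bounded, so logarithmic cut-offs show that they are null. The Riemann--Roch theorem and Lemma \ref{null} give
\[
\sum(m_j+1)\leqslant h^0(L_+)+h^0(L_-)\leqslant4I .
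\]
The density at infinity is $\sum m_j$. By monotonicity $\Sigma\in\mathcal C(I,4I)$, and Theorem \ref{main} applies. The total curvature equals $2\pi(\deg L_++\deg L_-)$, so the genus and the number of ends are bounded too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bthm}]
Finite total curvature implies quadratic area growth by \cite{CO}, and finite index by \eqref{EM}. For non-holomorphic surfaces the converse is Theorem \ref{main}. A holomorphic surface of quadratic area growth has an algebraic curve as its image \cite{EFM}. It is then a finite covering of the normalisation of that curve, and so it has finite total curvature.
\end{proof}

\end{document}
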